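\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem,float}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dfc}{\operatorname{def}}

\title{Mixing Noncrossing Families: A $(32/31+\varepsilon)$-Approximation and Hardness of Approximation for Unweighted Non-Preemptive Throughput Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In unweighted nonpreemptive throughput maximization, every job has a processing time and a time window, and as many jobs as possible are to be completed on identical machines. For every fixed $\varepsilon>0$ and any number of machines, we obtain expected approximation ratio $32/31+\varepsilon$ in randomized polynomial time. This improves the ratio $12/11+\varepsilon$ of Cherniavskii et al., and hence both the polynomial and the pseudopolynomial guarantees of Tong and Xu. We also prove that the problem has no polynomial-time approximation scheme unless $\mathrm P=\mathrm{NP}$, which answers an open question. The hardness holds on one machine, with polynomially bounded time data and almost equal processing times.

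The algorithm coordinates a random mixture of many noncrossing families of jobs, so that the remaining duplicates can be repaired by matching. The lower bound rests on a PCP theorem whose queries follow a constant number of increasing maps.
\end{abstract}

\section{Introduction}

An instance of \emph{nonpreemptive throughput maximization} consists of $m$ identical machines and $n$ jobs. Job $j$ comes with a \emph{processing time} $p_j>0$ and a \emph{window} $[r_j,d_j)$, given by nonnegative integers in binary. A \emph{feasible schedule} chooses some jobs and gives each of them a machine and an interval of length $p_j$ in its window, so that intervals on one machine are disjoint. Let $\OPT$ be the largest possible number of chosen jobs, $T=\max_jd_j$, and $N$ the input length. A randomized algorithm has \emph{expected ratio} $\rho$ if its output is always feasible and contains at least $\OPT/\rho$ jobs in expectation.

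We prove an upper and a lower bound on the best achievable ratio.

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon>0$, there is a randomized algorithm with expected ratio $32/31+\varepsilon$ for unweighted nonpreemptive throughput maximization on any number of identical machines. It runs in time $n^{O_\varepsilon(1)}\poly(N)$.
\end{theorem}

\begin{theorem}\label{thm:hard}
For every fixed $m\ge1$ and $\delta>0$, there is $\varepsilon_0>0$ such that it is NP-hard to distinguish $m$-machine instances with $\OPT=n$ from those with $\OPT\le(1-\varepsilon_0)n$. This holds even when $T\le\poly(n)$ and $\max_jp_j\le(1+\delta)\min_jp_j$.
\end{theorem}

Thus, unless $\mathrm P=\mathrm{NP}$, there is no approximation scheme running in polynomial or pseudopolynomial time. The existence of a polynomial-time scheme is stated as open in \cite{AGTW,TX}.

We recall the ideas behind the earlier algorithms. Spieksma \cite{Spi} showed that a greedy rule has ratio $2$. Chuzhoy, Ostrovsky, and Rabani \cite{COR} cut time into \emph{blocks}, each holding boundedly many jobs of a nearly optimal schedule. They solved a linear program (LP) over block schedules, called \emph{configurations}, and sampled the blocks independently. A job may be sampled more than once, and the resulting ratio is $e/(e-1)+\varepsilon$. Im, Li, and Moseley \cite{ILM} reached $1.551+\varepsilon$, and ratios tending to one as $m$ grows.

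Armbruster, Grandoni, Tinguely, and Wiese \cite{AGTW} treated the sampled executions as \emph{slots} and computed a maximum matching between jobs and slots. The only loss that remains comes from \emph{duplicates}, jobs sampled in both the first and the last block of their window. They obtained $4/3+\varepsilon$, and $5/4+\varepsilon$ in pseudopolynomial time.

Tong and Xu \cite{TX} viewed each job as an edge between these two blocks. When two edges cross, the shorter job can use a spare slot of the longer one. A noncrossing family of edges can instead be \emph{coordinated}, that is, sampled without duplicates. This gave $17/13+\varepsilon$, and $21/17+\varepsilon$ in pseudopolynomial time. Cherniavskii, Koshelev, Kupavskii, Moiseev, Ozhegov, and Shekhovtsov \cite{CKK} organized the exchanges as a flow and extracted almost noncrossing families from minimum cuts. They coordinated two such families with a planar separator and obtained $12/11+\varepsilon$. They point out that a third family would need a new structural argument.

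\subsection{Sketch of our approach}

\paragraph{The algorithm.}
Let $F$ be the LP value and $W\le F/4$ the expected number of duplicates under independent sampling. As an illustration, suppose that the jobs form $k\ge3$ noncrossing families of equal weight, ordered by processing time, and that jobs from different families cross. The missing jobs of each family fill the spare slots of the next, so only the duplicates of one family are lost. If two whole families are coordinated, this loss is still $W/k$, which can be $F/12$. If a $2/k$ fraction of \emph{every} family is coordinated, the loss falls to
\[
 \frac1k\Bigl(1-\frac2k\Bigr)W\le\frac W8\le\frac F{32}.
\]

Lemma~\ref{lem:cluster} shows that any mixture of boundedly many pairs of noncrossing families can be coordinated by clusters of bounded size. We represent each family by a piecewise monotone involution of the line, and let every point follow one involution. The orbits of the resulting single map are easy to cluster. The mixture is found by averaging minimum cuts at increasing scales.

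\paragraph{The lower bound.}
Consider nested windows in which outer jobs are slightly longer than inner ones. A slot that exactly fits a job at one end of its window then fits no other job of the family. Such a family carries information along an order-preserving matching. A volume argument keeps a constant number of these families from interfering. We therefore need a hard constraint system that consists of a constant number of order-preserving matchings. Theorem~\ref{thm:pcp} constructs one from assignment testers, de Bruijn routing, a consistency test on arithmetic progressions, and monotone expanders.

Table~\ref{tab} compares the algorithm with its two predecessors. We take the job--slot matching from \cite{AGTW} and the crossing exchange from \cite{TX}. The relaxation, the use of flows and cuts, and the division of a missing job between two kinds of slots follow \cite{CKK}.

\begin{table}[htbp]
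\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Ingredient & \cite{TX} & \cite{CKK} & This paper\\
\midrule
Exchanges & disjoint pairs & flow & flows at many scales\\
Coordinated jobs & one family & two families & a mixture of families\\
Sampling structure & triangulation & planar separator & orbits of a random map\\
Polynomial-time ratio & $17/13+\varepsilon$ & $12/11+\varepsilon$ & $32/31+\varepsilon$\\
\bottomrule
\end{tabular}
\caption{Comparison with the closest earlier algorithms.}\label{tab}
\end{table}

\subsection{Related work}

APX-hardness was known when each job has an explicit list of intervals \cite{Spi}, and when jobs have different demands for a shared resource \cite{AGHTW}. Neither result covers the present problem. An approximation scheme exists for a fixed number of machines and of distinct processing times \cite{HRS}. There is also a quasipolynomial scheme for machines of speed $1+\varepsilon$ \cite{ILMT}. By Theorem~\ref{thm:hard}, the extra speed is necessary unless NP has quasipolynomial algorithms.

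Monotone expanders of constant degree are due to Bourgain and Yehudayoff \cite{BY}. Our use of them follows the monotone replacement product of Dvir and Wigderson \cite{DW}; see \cite{DSW} for the passage from monotone matchings to nested arcs. Routing followed by a direct product test was used to build PCPs in \cite{DM,BMV}. We adapt that plan so that it respects a linear order.

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up the relaxation and proves the clustering lemma. Section~\ref{sec:round} analyzes the rounding, and Section~\ref{sec:impl} proves Theorem~\ref{thm:main}. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard} and can be read independently. Appendix~\ref{app} derives the partition.

\section{Partitions, configurations, and clusters}\label{sec:prelim}

Fix $m$ and a loss parameter $\eta=1/q$, where $q\ge100$ is an integer. Discard the jobs with $p_j>d_j-r_j$. We write $[M]=\{1,\dots,M\}$ and $x^+=\max\{x,0\}$.

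\subsection{Blocks, segments, and superblocks}

Let $\B$ be a partition of $[0,T)$ into intervals, called \emph{blocks}. The \emph{boundary blocks} of a job are the first and last blocks that meet its window. The job is \emph{local} if they coincide and \emph{global} otherwise. Grouping the blocks from the left, $s$ at a time, gives the \emph{$s$-segments}; the last one may be shorter. Job $j$ \emph{spans} an $s$-segment if that segment lies strictly between the $s$-segments containing its boundary blocks. A spanned segment is contained in the window of $j$.

Each partition comes with an integer $K$. Its \emph{superblocks} are the $\Lambda(K)$-segments, for a function $\Lambda$ chosen in Section~\ref{sec:mix}. A job is \emph{eligible} in its boundary blocks and in the blocks of the superblocks that it spans.

The following variant of the partition of \cite{AGTW} is essentially the one in \cite{CKK}. Appendix~\ref{app} gives the short derivation.

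\begin{lemma}\label{lem:partition}
Fix $m$, $\eta$, and a computable function $\Lambda$. In polynomial time, one can either solve the instance exactly or compute $q$ candidates $(\B,K)$ with $K=O_{m,\eta,\Lambda}(1)$ and $|\B|\le\eta\OPT$. For some candidate, a feasible schedule of at least $(1-2\eta)\OPT$ jobs places each job inside an eligible block and at most $K$ jobs in each block.
\end{lemma}

\subsection{Configurations and placement mass}\label{sec:lp}

Fix a candidate and write $\Lambda=\Lambda(K)$. A \emph{configuration} of $B$ is a set of at most $K$ jobs eligible in $B$ that can be scheduled inside $B$. We store one such schedule for each configuration. The LP has a distribution $x_B$ on the configurations of each block. For every set $U$ of at most $\Lambda$ blocks, it also has a distribution $\mu_U$ on tuples $(C_B)_{B\in U}$ of pairwise disjoint configurations, with marginals $x_B$. Let $y_{j,B}$ be the probability under $x_B$ that $j$ is selected. We require $\sum_By_{j,B}\le1$ for every job and maximize $F=\sum_{j,B}y_{j,B}$. Clearly $F\le K|\B|$. For the candidate singled out by Lemma~\ref{lem:partition}, we have $F\ge(1-2\eta)\OPT$.

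Fix an optimal solution. For a global job $j$, let $a_j,b_j$ be its marginals at its left and right boundary blocks. Let $z_{j,S}$ be its mass in a spanned superblock $S$, and put
\[
 z_j=\sum_Sz_{j,S},\qquad Z=\sum_jz_j,\qquad w_j=a_jb_j.
\]
Thus $a_j+b_j+z_j\le1$. Let $H$ be the set of \emph{heavy} jobs, the global jobs with $a_j,b_j\ge\eta$. Each block is a boundary of at most $Kq$ heavy jobs. Since $w_j\le(a_j+b_j)/4$ always, and $w_j\le\eta(a_j+b_j)$ outside $H$,
\begin{equation}\label{eq:W}
 W:=\sum_{j\in H}w_j\le\frac F4,\qquad
 \sum_{j\text{ global},\,j\notin H}w_j\le\eta F.
\end{equation}

\subsection{Clustering a mixture of noncrossing families}

Two edges on an ordered vertex set \emph{cross} if they can be written as $uv$ and $u'v'$ with $u<u'<v<v'$. An edge set with no such pair is \emph{noncrossing}. The parts of a partition will be called \emph{clusters}. A random partition of an $M$-element set is \emph{$\rho$-local} if its clusters have size at most $\rho$, it is a function of at most $M$ independent random variables, and changing one variable changes the cluster of at most $\rho$ elements.

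\begin{lemma}\label{lem:cluster}
For all $\ell,D,\eta$, there is a computable integer $\rho=\rho(\ell,D,\eta)$ with the following property. Consider a multigraph on $[M]$, where $M\ge\rho$, with at most $D$ edges at each vertex and loops allowed. Let $(A_i^0,A_i^1)$ be at most $\ell$ pairs of noncrossing edge sets, with weights $\lambda_i>0$ summing to one. In polynomial time, one can sample a $\rho$-local partition of $[M]$ such that all but $\eta M$ edges $e$ satisfy
\[
 \Pr[\text{both ends of $e$ are in one cluster}]
 \ge\sum_{i:\,e\in A_i^0\cup A_i^1}\lambda_i-\eta.
\]
\end{lemma}

\begin{proof}
By repeating a pair and splitting its weight, assume that there are exactly $\ell$ pairs. Put $R=\lceil2(\ell+1)/\eta\rceil$.

We use min-wise selection \cite{Bro}. Regard a multiset as the set of pairs $(\omega,c)$, where $c$ runs from one to the multiplicity of $\omega$. Give all possible pairs independent uniform priorities. The multiset \emph{selects} the element $\omega$ in its pair of least priority. Two multisets $X,Y$ select different elements with probability at most $|X\triangle Y|/|X\cup Y|$.

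\emph{Step 1: cells.}
The length of an edge $uv$ is $|u-v|$. Let $t_0$ be large in terms of $\ell,D,\eta$. Among the numbers $t=t_0^{2^h}$ with $1\le h\le\lceil2D/\eta\rceil$, choose one for which at most $\eta M/2$ edges have length in $[\sqrt t,t)$. Declare these edges \emph{exceptional}. Edges of smaller length are \emph{short}, and edges of length at least $t$ are \emph{long}.

Identify vertex $v$ with the real interval $(v-1,v)$. The intervals $[at,(a+1)t)$, $a\in\Z$, that contain vertices are the \emph{cells}. We will have $\rho\ge t$, so there are at most $2M/t$ cells. A long edge joins different cells.

\emph{Step 2: involutions.}
Fix a set $A_i^b$. Place the ends of its long edges at distinct points of their vertex intervals, keeping them noncrossing. To do so, list at each vertex the edges going left, nearest first, then those going right, farthest first, and nest parallel edges.

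The long edges between two given cells form a \emph{bundle}, and they are nested. The bundles are the edges of a simple outerplanar graph on the cells, so there are at most $4M/t$ of them. Take the convex hulls of the left ends and of the right ends of a bundle. Any long edge of $A_i^b$ with an end in one hull must have its other end in the other hull, and so belongs to the bundle. Hence all the hulls are disjoint.

Enlarge the hulls slightly to disjoint open intervals inside their cells. Map the two intervals of each bundle onto each other by a decreasing piecewise linear bijection and its inverse, exchanging the ends of every edge. This defines a partial involution $g_i^b$ of the line. It moves each point of its domain to a different cell.

Call the endpoints of these intervals, for all $i$ and $b$, and the endpoints of the cells \emph{special}. Consider all compositions of at most $3R$ of the $2\ell$ involutions, including the identity. The \emph{itinerary} of a point records, for each composition, whether it is defined there and which cell contains the image. A \emph{breakpoint} is a point that some such composition sends to a special point. Compositions are injective, so there are $O_{\ell,R}(M/t)$ breakpoints.

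The itinerary is constant on an interval without breakpoints. Indeed, suppose that a composition is defined and continuous on it. The image is an interval without special points. It therefore lies in one cell, and each involution is either continuous on all of it or undefined on all of it. The claim follows by induction on the length of the composition.

Declare an edge exceptional also if one of its vertices is within distance $\sqrt t+1$ of a breakpoint. This adds $O_{\ell,R}(DM/\sqrt t)\le\eta M/2$ edges if $t_0$ is large enough.

\emph{Step 3: orienting each pair.}
Fix $i$. For a point $z=z_0$, define
\[
 z_1=g_i^0(z_0),\quad z_2=g_i^1(z_1),\ \dots,\qquad
 z_{-1}=g_i^1(z_0),\quad z_{-2}=g_i^0(z_{-1}),\ \dots,
\]
alternating the two maps for as long as they are defined. The \emph{type} of $z$ is the list of the cells of $z_{-R},\dots,z_R$, with blanks for undefined points. The sequence belonging to $z_a$ is $(z_{a+h})_h$ for even $a$, and $(z_{a-h})_h$ for odd $a$.

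If $a$ is even, $a'$ is odd, and $|a-a'|\le2R+1$, then $z_a$ and $z_{a'}$ have different types. To see this, choose $|h|\le R$ so that $a+h$ and $a'-h$ are consecutive indices between $a$ and $a'$. Consecutive points lie in different cells, so the two types differ in position $h$.

Let $\sigma_i(z)$ be the type selected by the multiset of types of the defined points among $z_{-R},\dots,z_R$. Let $\kappa_i(z)\in\{0,1\}$ be the parity of an index in $[-R,R]$ at which this type occurs. It is well defined by the preceding paragraph.

Suppose that $z'$ is $z_1$ or $z_{-1}$. The multisets of $z$ and $z'$ are either equal, or have symmetric difference of size at most two and union of size at least $R$. Hence
\begin{equation}\label{eq:same}
 \Pr[\sigma_i(z)\ne\sigma_i(z')]\le2/R.
\end{equation}
If $\sigma_i(z)=\sigma_i(z')$, then all occurrences of this type in the two ranges have the same parity in the sequence of $z$. Parities are reversed in the sequence of $z'$, so $\kappa_i(z)\ne\kappa_i(z')$.

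\emph{Step 4: mixing the pairs.}
Independently activate each pair $(i,\sigma)$, where $\sigma$ is a type, with probability $\lambda_i/(\lambda_i+\dots+\lambda_\ell)$. A point $z$ \emph{follows} the least $i$ for which $(i,\sigma_i(z))$ is active. Given the priorities, it follows $i$ with probability exactly $\lambda_i$. If $z$ follows $i$, put
\[
 f(z)=g_i^{\kappa_i(z)}(z),
\]
or $f(z)=z$ if this is undefined. Using fresh priorities, let the \emph{label} of $z$ be the cell selected by the multiset of cells of $z,f(z),\dots,f^{R-1}(z)$. Given $f$, the points $z$ and $f(z)$ have different labels with probability at most $2/R$.

Two vertices are in the same cluster if their midpoints have the same label. For fixed random choices, $\sigma_i(z)$, $\kappa_i(z)$, and the label of $z$ depend only on the itinerary of $z$. In particular, a short edge that is not exceptional always lies in a cluster.

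Let $e=uv$ be long and not exceptional. All these quantities are then constant on the interval of $u$ and on that of $v$. Let $I$ be the set of indices $i$ with $e\in A_i^0\cup A_i^1$, and fix $b_i$ with $e\in A_i^{b_i}$. By \eqref{eq:same}, with probability at least $1-2\ell/R$ we have $\sigma_i(u)=\sigma_i(v)$ for all $i\in I$. Condition on priorities of Step~3 for which this holds.

For $i\in I$, exactly one end of $e$ has $\kappa_i=b_i$. Let $E_i$ be the event that this end follows $i$, so that $\Pr[E_i]=\lambda_i$. These events are disjoint: on $E_i$, index $i$ is active at both ends, so neither follows a larger index. On each $E_i$, the map $f$ sends a point of one end into the other. The edge thus lies in a cluster with probability at least
\[
 (1-2\ell/R)(1-2/R)\sum_{i\in I}\lambda_i\ge\sum_{i\in I}\lambda_i-\eta.
\]

\emph{Step 5: locality.}
Call two cells adjacent if an edge joins them. This graph has degree at most $tD$. Every vertex lies within distance $R$ of its label, so clusters have at most $t(tD+1)^R$ vertices. For each cell, collect into one variable the random choices for that cell and for the types centered at it. This variable influences labels only within distance $3R$. A changed label affects two clusters. We may therefore take $\rho=2t^2(tD+1)^{4R}$ for the largest possible $t$. Each label is computed by a bounded number of evaluations of the involutions.
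\end{proof}

Step~4 is a finite counterpart of the fact that the orbits of a single map can be approximated by simple equivalence relations; compare \cite{DJK}.

\section{Rounding the configuration solution}\label{sec:round}

We round a random partition of $\B$ into clusters of size at most $\Lambda$ as follows. Sample each cluster $U$ independently from $\mu_U$. Each execution in the stored schedules, together with its machine, is a \emph{slot}. Join a job to a slot if it can run inside both the slot and its window. A maximum matching in this graph is a feasible schedule. Let $A$ be its size.

If $|\B|\le\Lambda$, a single cluster repeats no job and gives $\E A\ge F$. For the rest of this section, assume $|\B|>\Lambda$.

\subsection{Exchange flows and their cuts}

For heavy jobs, write $j\to_sk$ if $p_j\le p_k$ and $j$ spans the $s$-segment of a boundary block of $k$. Then $j$ fits any slot of $k$ in that block. For $c\in[0,1]^H$, an \emph{exchange flow} assigns numbers $f_{jk}\ge0$ to the pairs $j\to_sk$, subject to
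\[
 \sum_kf_{jk}\le c_jw_j,\qquad \sum_jf_{jk}\le c_kw_k.
\]
The \emph{deficiency} $\dfc_s(c)$ is $\sum_jc_jw_j$ minus the largest total flow.

A pair $\alpha,\beta\in[0,1]^H$ is \emph{$s$-admissible} if $\beta_j\le\alpha_k$ whenever $j\to_sk$. The largest flow equals the least weight of a vertex cover in the bipartite graph of the relation $\to_s$. Let $1-\beta$ and $\alpha$ be the indicators of the two sides of such a cover. This gives an $s$-admissible pair of $0/1$ vectors with
\begin{equation}\label{eq:cut}
 \dfc_s(c)=\sum_{j\in H}c_jw_j(\beta_j-\alpha_j).
\end{equation}
Admissible pairs form a convex set. If $s$ divides $s'$, then $j\to_{s'}k$ implies $j\to_sk$, so every $s$-admissible pair is $s'$-admissible.

\subsection{Matching jobs to sampled slots}

One concentration estimate serves both the superblocks and the exchanges.

\begin{lemma}\label{lem:conc}
Let finitely many nonnegative random weights be arranged in $P$ ordered lists, with total expectation at most $K|\B|$. Suppose that they are functions of at most $2|\B|$ independent variables, and that changing one variable changes the weight vector by at most $C$ in $\ell_1$-norm. Let $\Delta_S$ be the largest absolute deviation of a prefix sum of list $S$ from its mean. If $P\le|\B|/(20KC^2)$, then $\E\sum_S\Delta_S\le|\B|$.
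\end{lemma}

\begin{proof}
Let list $S$ have total mean $\nu_S$. For each $h\in[2K]$, mark the first entry at which the cumulative mean reaches $h\nu_S/(2K)$. The marked entries and the maximal unmarked runs form at most $5K$ \emph{groups}. Each unmarked run has mean at most $\nu_S/(2K)$. Since weights are nonnegative, $\Delta_S$ is at most $\nu_S/(2K)$ plus the sum of the absolute deviations of the group totals.

By the Efron--Stein inequality \cite{Ste}, the variance of a function of independent variables is at most half the sum of its expected squared changes when one variable is resampled. The variances of all group totals therefore sum to at most $C^2|\B|$. Cauchy--Schwarz gives
$\E\sum_S\Delta_S\le|\B|/2+\sqrt{5KP\cdot C^2|\B|}\le|\B|$.
\end{proof}

Put $s^*(\rho)=40K(4K\rho+2Kq)^2$.

\begin{lemma}\label{lem:match}
Consider a $\rho$-local partition of $\B$, and let $\bar c_j$ be the probability that it separates the boundary blocks of $j$. If $s^*(\rho)\le s\le\Lambda$, then for every $c\in[0,1]^H$,
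\[
 \E A\ge(1-\eta)F-\dfc_s(c)-\sum_{j\in H}w_j(\bar c_j-c_j)^+-4|\B|.
\]
\end{lemma}

\begin{proof}
We construct a fractional matching, which suffices because the bipartite matching polytope is integral. Fix a maximum exchange flow. Route each $f_{jk}$ through one boundary block of $k$ whose $s$-segment is spanned by $j$.

\emph{Kept and released slots.}
A global job $j$ is sampled at both boundaries with probability $h_j=\bar c_jw_j$. Put $u_j=\max\{c_j,\bar c_j\}w_j$ if $j$ is heavy, and $u_j=h_j$ otherwise.

For a heavy job with $u_j>0$, write $u_j=u_j^L+u_j^R$, where the two terms are at least the flow entering $j$ through its left and right boundaries. Choose a side with probabilities $u_j^L/u_j$ and $u_j^R/u_j$. If $j$ is sampled at both boundaries, it \emph{releases} its slot on the chosen side. If it is sampled only at the chosen boundary, it releases that slot with probability $(u_j-h_j)/(a_j-h_j)$ on the left, or $(u_j-h_j)/(b_j-h_j)$ on the right. These are probabilities because $h_j\le u_j\le w_j<\min\{a_j,b_j\}$. Altogether, $j$ releases a left slot with probability $u_j^L$ and a right slot with probability $u_j^R$.

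Every job that has an unreleased slot of its own in a boundary block keeps one such slot. This includes the sampled local jobs. A global job keeps a slot with probability $a_j+b_j-u_j$. The expected number of kept slots is thus $F-Z-\sum_ju_j$. A global job that keeps no slot is \emph{free}, and this has probability
\[
 D_j=1-a_j-b_j+u_j\ge z_j+u_j.
\]

\emph{Pools.}
Form one pool for every superblock and a separate pool for every $s$-segment. The pool of a superblock $S$ contains the slots in $S$ of jobs that span $S$. A free job $j$ \emph{offers} it the amount $z_{j,S}/D_j$. The pool of an $s$-segment contains the released slots in that segment. A free heavy job $j$ offers it the flow from $j$ routed through the segment, divided by $D_j$. The offers of a job total at most $(z_j+u_j)/D_j\le1$. No slot belongs to two pools, and no kept slot belongs to a pool.

A job spans every interval to whose pool it makes an offer. It therefore fits every slot of that pool of length at least $p_j$. By max-flow min-cut, the pool has a fractional matching, within the offered amounts, of value
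\begin{equation}\label{eq:pool}
 \min_{\theta\ge0}\bigl[(\text{total offer of jobs with }p_j\le\theta)
 +(\text{number of slots longer than }\theta)\bigr].
\end{equation}
Suppose first that the offers and slot counts are replaced by their means. The superblock pools then have total value at least $Z$, since each job can be matched to its own mass. The segment pools have total value at least $\sum f_{jk}$, as the exchange flow shows.

\emph{Deviation from the means.}
The experiment is a function of the variables of the partition and of one seed per block. A seed drives the sample of a cluster when its block is the leftmost member. It also holds the release coins of the heavy jobs with that left boundary. Changing one variable changes at most $\rho$ configurations and the coins of at most $Kq$ jobs. Index slots by their job and block. Then the vector of offers and the vector of pool slot indicators each change by at most $C=4K\rho+2Kq$ in $\ell_1$-norm.

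There are at most $2|\B|/s\le|\B|/(20KC^2)$ pools of each kind. In each pool, list the offers by increasing processing time and the slots by decreasing length. The two terms in \eqref{eq:pool} are then prefix sums. Apply Lemma~\ref{lem:conc} to the offers and to the slots, for each kind of pool; each of these four systems has total mean at most $F$. We obtain
\[
 \E A\ge F-\sum_ju_j+\sum_{j,k}f_{jk}-4|\B|.
\]
The definition of $u_j$ and \eqref{eq:W} finish the proof.
\end{proof}

\subsection{Choosing the mixture}\label{sec:mix}

Lemma~\ref{lem:match} needs segments much larger than the clusters. The clusters, in turn, are much larger than the segments on which the noncrossing families are defined. We therefore use increasing scales. Put $s_0=1$ and
\[
 \rho_t=s_t\cdot\rho(2^t,s_tKq,\eta),\qquad
 s_{t+1}=s_t\cdot s^*(\rho_t),\qquad
 \Lambda(K)=s_{q^2+1}.
\]
These numbers depend only on $K$ and $\eta$. Algorithm~\ref{alg} runs a conditional gradient iteration \cite{FW} that moves to the next scale at every step.

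\begin{algorithm}[htbp]
\caption{Rounding by a mixture of noncrossing families}\label{alg}
\begin{enumerate}[leftmargin=2em,itemsep=1pt]
\item Set $t=0$ and $\alpha=\beta=0\in[0,1]^H$.
\item Put $\xi_j=\beta_j-\alpha_j$ and $c_j=1-\min\{1,2\xi_j^+\}$ for $j\in H$.
\item If $\dfc_{s_{t+1}}(c)>(1/8+5\eta)W$, take an $s_{t+1}$-admissible pair $(\alpha',\beta')$ satisfying \eqref{eq:cut}. Replace $(\alpha,\beta)$ by $(1-\eta)(\alpha,\beta)+\eta(\alpha',\beta')$, increase $t$ by one, and go to step~2.
\item Sample the partition of $\B$ given by Lemma~\ref{lem:realize}.
\item Sample the clusters and return a maximum job--slot matching.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:stop}
Algorithm~\ref{alg} reaches step~4 with $t\le q^2$.
\end{lemma}

\begin{proof}
Let $\phi(x)$ equal $x$ for $x\le0$, equal $x-x^2$ on $[0,1/2]$, and equal $1/4$ for $x\ge1/2$. Then $c_j=\phi'(\xi_j)$ and $x\phi'(x)\le1/8$. Since $\phi'$ is $2$-Lipschitz, $\phi(x+h)\ge\phi(x)+h\phi'(x)-h^2$.

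An update changes $\xi_j$ by $\eta(\beta'_j-\alpha'_j-\xi_j)$, which has absolute value at most $2\eta$. By \eqref{eq:cut}, the potential $\sum_jw_j\phi(\xi_j)$ grows by at least
\[
 \eta\bigl(\dfc_{s_{t+1}}(c)-W/8\bigr)-4\eta^2W>\eta^2W.
\]
The potential starts at zero and never exceeds $W/4$.
\end{proof}

\begin{lemma}\label{lem:realize}
At step~4, one can sample a $\rho_t$-local partition of $\B$ such that $\bar c_j\le c_j+\eta$ for all but $|\B|$ heavy jobs.
\end{lemma}

\begin{proof}
By induction, $(\alpha,\beta)$ is $s_t$-admissible, and its entries are subset sums of the $t$ numbers $\eta(1-\eta)^i$, $0\le i<t$. Form a multigraph on the $s_t$-segments by joining the two boundary segments of each heavy job. At most $s_tKq$ edges meet a vertex. There are at least $\rho_t/s_t$ vertices, because $|\B|>\Lambda\ge\rho_t$.

For $\theta\in[0,1)$, let $I_\theta=\{j\in H:\alpha_j\le\theta<\beta_j\}$. This set is noncrossing. Otherwise it would contain crossing jobs with $p_j\le p_k$. Then $j\to_{s_t}k$, and $\theta<\beta_j\le\alpha_k\le\theta$, a contradiction.

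Choose $\theta$ uniformly in $[0,1/2)$. The pair $(I_\theta,I_{\theta+1/2})$ takes at most $2^t$ values. It contains $j$ exactly when $\theta$ lies in the image of $[\alpha_j,\beta_j)$ modulo $1/2$. This has probability $\min\{1,2\xi_j^+\}=1-c_j$. Apply Lemma~\ref{lem:cluster} to this distribution of pairs, and replace every segment by its blocks.
\end{proof}

\begin{theorem}\label{thm:round}
Algorithm~\ref{alg} returns a feasible schedule with $\E A\ge(31/32-3\eta)F-5|\B|$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:match} with $\rho=\rho_t$ and $s=s_{t+1}$; Lemma~\ref{lem:stop} gives $s\le\Lambda$. The stopping rule bounds the deficiency. Lemma~\ref{lem:realize} gives $\sum_jw_j(\bar c_j-c_j)^+\le\eta W+|\B|$. Hence
\[
 \E A\ge(1-\eta)F-(1/8+6\eta)W-5|\B|,
\]
and $W\le F/4$.
\end{proof}

\section{Implementation and approximation guarantee}\label{sec:impl}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
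First let $m$ be fixed. Apply Lemma~\ref{lem:partition} with the function $\Lambda$ of Section~\ref{sec:mix}. Solve and round the LP for every candidate, and return the largest schedule.

Configurations are enumerated by trying all job sets, machine assignments, and orders, and starting each job as early as possible. The LP has size $n^{O(K\Lambda)}$. The rounding needs $O(q^2)$ flow computations, one clustering, and one matching. The running time is therefore $n^{O_{m,\eta}(1)}\poly(N)$.

There are polynomially many random choices. Using $O(\log(n/\eta))$ bits for each, we can make the output distribution agree with the ideal one up to total variation distance $\eta/n$. This costs at most $\eta$ in expectation and does not affect feasibility. For the candidate singled out by Lemma~\ref{lem:partition}, the expected throughput is at least
\[
 (31/32-3\eta)(1-2\eta)\OPT-5\eta\OPT-\eta\ge(31/32-11\eta)\OPT.
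\]
Choose $\eta$ small in terms of $\varepsilon$.

For general $m$, we use \cite[Theorem~1.2]{ILM}. For every fixed $\delta>0$, it gives a randomized polynomial-time algorithm with expected throughput $(1-O(\sqrt{\log m/m})-\delta)\OPT$. With $\delta=1/64$, this is at least $\frac{31}{32}\OPT$ once $m$ exceeds an absolute constant. Below that constant, use the algorithm above.
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

The notation of this section is independent of Sections~\ref{sec:prelim}--\ref{sec:impl}.

\subsection{Ordered systems and networks}

An \emph{ordered system} of \emph{arity} $d$ and \emph{width} $\ell$ has a linearly ordered finite set $V$ of variables and a nonempty list of tests. Labels of variables are bit strings of a common length at most $\ell$. A test $\tau$ consists of $d$ strictly increasing partial maps $\pi_{\tau,1},\dots,\pi_{\tau,d}$ from $V$ to $V$, and a circuit $\Phi_{\tau,v}$ of size at most $\ell$ for each $v\in V$. This circuit reads the labels of $v$ and of those $\pi_{\tau,i}(v)$ that are defined.

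The system is \emph{satisfiable} if some labeling passes all circuits. It has \emph{gap} $\gamma$ if every labeling fails for at least a $\gamma$ fraction of the pairs $(\tau,v)$. A \emph{network} is a system with a single test. For a network we drop $\tau$ and let $\pi_0$ be the identity. We regard $\Phi_v$ as a predicate on $d+1$ labels that ignores the positions of undefined maps.

\begin{theorem}\label{thm:pcp}
There are constants $d$ and $\gamma>0$ such that, for networks of arity $d$ with one-bit labels, it is NP-hard to distinguish satisfiable networks from networks with gap $\gamma$.
\end{theorem}

Call a transformation \emph{faithful} if it preserves satisfiability, turns gap $\gamma$ into gap $\Omega(\gamma)$, and outputs arity $O(1)$. Here and in the next three lemmas, implied constants depend only on the input arity. Products are ordered lexicographically. If the domain of a map splits into $O(1)$ parts on each of which it increases, we may use it in a test by treating the parts as separate maps.

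Besides ordinary explicit expanders and codes, we use four known results.

\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item \emph{Monotone expanders} \cite{BY}. There are constants $d_0,c_0>0$ with the following property. Given $M$, one can construct in time $\poly(M)$ an integer $M'\ge M$ and $d_0$ strictly increasing partial maps $\psi_i$ on $[M']$ such that $|\bigcup_i\psi_i(X)|\ge(1+c_0)|X|$ whenever $|X|\le M'/2$.
\item \emph{Assignment testers} \cite[Corollary~9.3]{Din}. For every $\delta>0$, there are $\gamma_0>0$ and a polynomial-time algorithm that converts a circuit into a list of constraints. Each constraint reads a bounded number of input and auxiliary bits. Every accepted input extends to an assignment satisfying all constraints. If an assignment violates less than a $\gamma_0$ fraction, its input part is within relative distance $\delta$ of an accepted input.
\item \emph{Routing} \cite{Ben}, see also \cite[Section~4.1]{DM}. Let $M=2^\nu$. The de Bruijn graph on $\{0,\dots,M-1\}$ has arcs from $x$ to $2x$ and $2x+1$ modulo $M$. For any permutation $\sigma$, one can find in polynomial time walks of length $2\nu$ from each $x$ to $\sigma(x)$, using arcs in either direction, such that no two walks are at the same node at the same time.
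\item \emph{Linearity testing} \cite{BCHKS}. If $f:\mathbb F_2^k\to\mathbb F_2$ satisfies $f(u)+f(u')=f(u+u')$ for all but a $\delta$ fraction of pairs, then $f$ is within relative distance $\delta$ of a linear function.
\end{enumerate}

\begin{lemma}\label{lem:merge}
A faithful polynomial-time transformation turns an ordered system of width $\ell$ into a network of width $O(\ell)$ with the same label length.
\end{lemma}

\begin{proof}
Apply (K1) with $M$ equal to the number of tests. Repeat the tests as evenly as possible so that they are indexed by $[M']$; the gap remains at least $\gamma/2$. The new variables are $(\tau,v)\in[M']\times V$. The maps
\[
 (\tau,v)\mapsto(\tau,\pi_{\tau,i}(v))\quad(i\le d),\qquad
 (\tau,v)\mapsto(\psi_i(\tau),v)\quad(i\le d_0)
\]
are increasing. At $(\tau,v)$, check $\Phi_{\tau,v}$ along the first maps and equality of labels along the second. Satisfiability is preserved.

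Suppose that a labeling fails at a $\beta$ fraction of the new variables. Give each $v\in V$ a most frequent label in $[M']\times\{v\}$. Any other label class $X$ there has size at most $M'/2$, so at least $c_0|X|/d_0$ of its members fail an equality check. Hence at most a $d_0\beta/c_0$ fraction of the new variables disagree with the chosen labels. Each is read by at most $d+1$ circuits $\Phi_{\tau,v}$, since increasing maps are injective. Thus $\gamma/2\le\beta+(d+1)d_0\beta/c_0$.
\end{proof}

\subsection{Reducing the width}

\begin{lemma}\label{lem:shrink}
A faithful polynomial-time transformation turns a network of width $\ell\ge2$ into an ordered system of width $O(\log^3\ell)$.
\end{lemma}

\begin{proof}
Encode labels by a binary linear code $E$ of relative distance at least $1/4$, whose length $L=\poly(\ell)$ is a power of two. A Reed--Solomon code concatenated with a Hadamard code suffices. We build a gadget for each $v\in V$.

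\emph{Step 1: nodes and wires.}
Apply (K2), with $\delta=1/(40(d+1))$, to a circuit that accepts exactly the strings $(E(a_0),\dots,E(a_d))$ for which $\Phi_v$ accepts $(a_0,\dots,a_d)$. Choose a sufficiently large $M=2^\nu=\poly(\ell)$, common to all $v$, that is at least $L$ and at least the number of constraints. Repeat the constraints as evenly as possible, so that each \emph{node} $x\in\{0,\dots,M-1\}$ has one.

Node $x$ holds private copies of the bits in its constraint. For $0\le r\le d$, it also holds a copy of bit $x\bmod L$ of the $r$th input word, called its $r$th \emph{port bit}. Connect all copies of each bit by a bounded-degree edge expander. Its edges, called \emph{wires}, demand equality. Every node meets $O(1)$ wires.

Suppose that at most $\beta M$ constraints and wires are violated. By expansion, $O(\beta M)$ copies differ from the majority value of their bit. The majority values then violate an $O(\beta)$ fraction of the tester's constraints. For a small enough constant $\beta$, (K2) yields the following conclusion.
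\begin{quote}
$(*)$ There is a tuple $(a_0^v,\dots,a_d^v)$ accepted by $\Phi_v$ such that, for each $r$, the $r$th port bit of node $x$ equals $E(a_r^v)_{x\bmod L}$ for all but $M/20$ nodes.
\end{quote}

\emph{Step 2: routing.}
Orient the wires and split them into $O(1)$ partial permutations of the nodes. Route them by (K3). The \emph{record} of a node consists of its copies and one bit for each visit of a wire's walk. It has $O(\nu)$ bits.

Choose a prime $p$ with $M<p<2M$, and regard the nodes as elements of $\Z_p$. The other elements have dummy records. Each de Bruijn arc has the form $x\to\lambda(x)$ for one of the four permutations
\[
 \lambda(x)=2x+b\quad\text{of }\Z_p,\qquad b\in\{0,1,-M,1-M\}.
\]
The \emph{condition} at a node $x$ reads the records of $x$ and of its four images. It checks the constraint of $x$. It checks that each walk starting or ending at $x$ carries the value of the corresponding copy there. It also checks that each walk keeps its bit when it traverses, in either direction, an arc with tail $x$. The conditions at the other elements of $\Z_p$ always hold.

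A violated wire causes a failure at some node of its walk, and each node lies on $O(\nu)$ walks. So $(*)$ holds whenever at most $\beta'p/\nu$ conditions fail, for a constant $\beta'>0$.

\emph{Step 3: the new system.}
Let $Q=C\nu$ for a large constant $C$; we may assume $Q<p$. The variables are $(v,h,k,y)\in V\times\Z_p^3$. A label is a $Q\times Q$ array of records. Entry $(i,j)$ is meant to be the record of $y+ih+jk$ in the gadget of $v$. There is one test for each $(s,i,i')\in\Z_p\times[Q]^2$. At $(v,h,k,y)$ it makes three checks.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Every entry satisfies the condition of the element it represents. The record of the image under $\lambda$ is read from the same position of the array at $(v,2h,2k,\lambda(y))$. Moreover, whenever $\pi_r(v)$ is defined, the $r$th port bit of every entry equals the $0$th port bit in the same position at $(\pi_r(v),h,k,y)$.
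\item Row $i$ equals row $i'$ of the array at $(v,h+s,k,y+ih-i'(h+s))$.
\item Column $i$ equals column $i'$ of the array at $(v,h,k+s,y+ik-i'(k+s))$.
\end{enumerate}

In each of these maps, once the earlier coordinates are fixed, a coordinate in $\Z_p$ is transformed by $x\mapsto x+c$ or $x\mapsto2x+c$ modulo $p$. Such a transformation has at most three increasing pieces on $\{0,\dots,p-1\}$. Classifying variables by the pieces containing their three coordinates splits the map into at most $27$ increasing maps. The arity is therefore $O(1)$, and the width is $O(Q^2\nu)=O(\log^3\ell)$. A satisfying labeling of the network gives records satisfying all conditions. With all dummy records zero, their arrays pass every check.

\emph{Step 4: soundness.}
Fix a labeling. Call $v$ \emph{good} if a random test at a random variable $(v,h,k,y)$ fails with probability at most $1/200$. Fix a good $v$. A \emph{view} of $x\in\Z_p$ is a tuple $(h,i,k,j)$. It refers to entry $(i,j)$ of the array at $(v,h,k,x-ih-jk)$.

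Let $e_1(x)$ be the probability that (i) fails at the array of a random view of $x$. Let $e_2(x)$ be the probability that the row of a random view changes its contents when $(h,i)$ is resampled. Define $e_3(x)$ likewise for the column and $(k,j)$. The means of these functions are the failure probabilities of (i)--(iii), so each is at most $1/200$.

Each of the three functions has the form $e(x)=\E_{k,j}f(k,x-jk)$ with $f:\Z_p^2\to[0,1]$. For $e_1$, let $f(k,z)$ be the probability over $h,i$ that (i) fails at $(v,h,k,z-ih)$. For $e_2$, let it be the probability over $h,i,h',i'$ that row $i$ at $(v,h,k,z-ih)$ differs from row $i'$ at $(v,h',k,z-i'h')$. For $e_3$, exchange the roles of rows and columns. Put $\psi=e-\E e$. For uniform $(k,z)$, the points $z+jk$ with $j\in[Q]$ are uniform and pairwise independent. Hence
\[
 \E\psi^2=\E[e\psi]
 =\E_{k,z}\Bigl[f(k,z)\,\frac1Q\sum_{j}\psi(z+jk)\Bigr]
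 \le\sqrt{\E\psi^2/Q},
\]
so $e$ has variance at most $1/Q$. Call $x$ \emph{clean} if $e_1(x),e_2(x),e_3(x)\le1/100$. By Chebyshev's inequality, all but $O(p/Q)$ elements are clean.

Give each $x$ its most frequent record over all views. If $x$ is clean, two independent views agree with probability at least $0.98$, as one sees by resampling $(h,i)$ and then $(k,j)$. The chosen record therefore appears in at least a $0.98$ fraction of the views.

Suppose that $x$ and its four images are clean. If $(h,i,k,j)$ is a uniform view of $x$, then $(2h,i,2k,j)$ is a uniform view of $\lambda(x)$, and it is the entry read by (i). With probability at least $1-5\cdot0.02-0.01>0$, check (i) passes and all five entries equal the chosen records. So the chosen records satisfy the condition at $x$. Only $O(p/Q)$ conditions fail, and $(*)$ holds if $C$ is large.

Now let $v$ and $u=\pi_r(v)$ both be good. The same argument shows that the $r$th port bit for $v$ equals the $0$th port bit for $u$ at every node that is clean for both. For large $C$, this excludes at most $M/20$ nodes. By $(*)$, the words $E(a_r^v)$ and $E(a_0^u)$ have relative distance at most $3/20<1/4$, so $a_r^v=a_0^u$.

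Label each good $v$ by $a_0^v$, and the others arbitrarily. Then $\Phi_v$ holds whenever all defined $\pi_r(v)$, $0\le r\le d$, are good. If the network has gap $\gamma$, at least a $\gamma/(d+1)$ fraction of $V$ is therefore not good. The new system has gap $\gamma/(200(d+1))$.
\end{proof}

The last reduction places the long-code test of \cite{BGS} in an integer box, where translations are increasing.

\begin{lemma}\label{lem:bool}
A faithful transformation turns a network of width $\ell$ into an ordered system of width $O(1)$ with one-bit labels. Its running time is polynomial in the input size and $2^{2^{O(\ell)}}$.
\end{lemma}

\begin{proof}
Let $A$ be the set of $(d+1)$-tuples of labels. There is a bit $g(v,x)$ for each $v\in V$ and $x\in[2|A|]^A$. Call $x$ \emph{inner} if no coordinate equals $2|A|$. At least half of the points are inner, and the circuits at all other points accept.

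A test is indexed by $u,u',z\in\{0,1\}^A$ and a Boolean function $\zeta$ on labels. For inner $x$ and $o\in\{0,1\}^A$, put
\[
 f_v(o)=g(v,x+o)\oplus g(v,x),\qquad
 \tilde f_v(o)=f_v(o\oplus z)\oplus f_v(z).
\]
Let $\chi_v\in\{0,1\}^A$ indicate the tuples accepted by $\Phi_v$, and let $\zeta_r=(\zeta(a_r))_{a\in A}$. Writing $uu'$ for the coordinatewise product, the test checks at $(v,x)$ that
\[
 f_v(u)\oplus f_v(u')=f_v(u\oplus u'),\qquad
 \tilde f_v(u)\tilde f_v(u')=\tilde f_v(uu'),\qquad
 \tilde f_v(\chi_v)=1,
\]
and that $\tilde f_v(\zeta_r)=\tilde f_{\pi_r(v)}(\zeta_0)$ whenever $\pi_r(v)$ is defined. Every query has the form $(v,x)\mapsto(\pi_r(v),x+o_v)$, with $o_v$ independent of $x$, and is increasing. Given a satisfying labeling, put $g(v,x)=x_a\bmod2$, where $a$ is the tuple read by $\Phi_v$. Then $f_v(o)=o_a$, and all checks pass.

For soundness, fix an inner $x$. Call $v$ good if at most a $1/100$ fraction of the tests fail at $(v,x)$. By (K4), $f_v$ is then within distance $1/100$ of a function $o\mapsto\bigoplus_{a\in X}o_a$. For every $o$, the value $\tilde f_v(o)$ agrees with this function with probability at least $0.98$ over $z$.

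If $|X|\ge2$, the nonzero bilinear form $\bigoplus_{a\ne a'\in X}u_au'_{a'}$ equals one with probability at least $1/4$. The second check would fail with probability at least $1/4-0.06$. Hence $|X|\le1$, and the third check forces $X=\{a^v\}$ with $a^v$ accepted by $\Phi_v$. If $v$ and $\pi_r(v)$ are good and $a_r^v\ne a_0^{\pi_r(v)}$, the last check fails with probability at least $1/2-0.04$, which is impossible. As in the previous proof, at least a $\gamma/(d+1)$ fraction of $V$ is not good. Averaging over $x$ gives gap $\gamma/(200(d+1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcp}]
A circuit of size $n$ is a network with one variable and width $n$. It has gap one if it is unsatisfiable. Apply Lemma~\ref{lem:shrink} followed by Lemma~\ref{lem:merge}, three times. The width becomes $\ell=O((\log\log\log n)^3)$, so $2^{2^{O(\ell)}}\le\poly(n)$. Finish with Lemmas~\ref{lem:bool} and~\ref{lem:merge}. We used eight faithful polynomial-time transformations, so the final arity and gap are absolute constants.
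\end{proof}

\subsection{From networks to schedules}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take a network from Theorem~\ref{thm:pcp}. We may assume that every $\Phi_v$ accepts some tuple, since otherwise the network is visibly unsatisfiable. We begin with $m=1$.

\emph{An ordered exact cover problem.}
For each $v\in V$, create two \emph{head} elements $(v,\mathrm{var})$ and $(v,\mathrm{con})$. For each defined $\pi_r(v)$, $0\le r\le d$, create elements $(v,r,0)$ and $(v,r,1)$. Create the sets
\begin{align*}
 &\{(v,\mathrm{var})\}\cup\{(u,r,1-b):\pi_r(u)=v\}
 &&\text{for each bit }b,\\
 &\{(v,\mathrm{con})\}\cup\{(v,r,b_r):\pi_r(v)\text{ is defined}\}
 &&\text{for each tuple }(b_r)\text{ accepted by }\Phi_v.
\end{align*}
A satisfying labeling gives an exact cover. Conversely, suppose that some family of sets covers all but $\mu$ elements exactly once. Label $v$ by the bit of the set covering $(v,\mathrm{var})$ when this set is unique. Then $\Phi_v$ holds if $(v,\mathrm{con})$, all $(v,r,b)$, and all $(\pi_r(v),\mathrm{var})$ are covered exactly once. So at most $(d+1)\mu$ circuits fail.

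Order the sets by the variable of their head, and the elements by their first coordinate, breaking ties arbitrarily. The \emph{kind} of a set is its form together with its bit or tuple. The kind of an element is its name without the variable. An \emph{incidence} is a pair $(S,x)$ with $x\in S$, and its \emph{class} is the pair of kinds. Number the classes $1,\dots,D$, where $D\ge d+1$ is a constant. Within a class, the variable of $S$ is the image of the variable of $x$ under one fixed $\pi_r$. Each class is thus an order-preserving matching between sets and elements.

Put $\Delta(x)=1$ if $x$ is not a head. For a head $x$, put $\Delta(x)=1-|S|$, where $S$ is any set containing $x$; these sets all have the same size, at least two. In each set $S$, the only subsets on which $\Delta$ sums to zero are $\varnothing$ and $S$. Also $\sum_x\Delta(x)=0$: every pair $(v,r)$ contributes two units through its own elements and $-1$ to each of two heads.

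\emph{The jobs.}
Let $Q>(2D+1)D$ be a constant integer, and put $P_c=Q^{D+1}+Q^c$. If there are $M$ sets, let $\theta(S)\in\{0,\dots,M-1\}$ be the number of sets after $S$, and put $U=DM$.

An incidence $(S,x)$ of class $c$ has two jobs. The \emph{plain} job has \emph{size} $P_c$, and the \emph{marked} job has size $P_c+\Delta(x)$. (Two versions of an item also appear in the classical reduction to $4$-Partition \cite{GJ}.) Both jobs have \emph{offset} $\theta(S)$. The processing time of a job is $U$ times its size, plus its offset.

Each set and each element has an interval, called its \emph{bin}. The \emph{capacity} of a set's bin is the sum of $P_c$ over its incidences. For an element $x$, it is this sum plus $\Delta(x)$. The length of a bin is $U$ times its capacity, plus the sum of the offsets of its incidences. The latter sum is less than $U$.

Place the set bins in increasing order, followed by the element bins in decreasing order. Separate consecutive bins by a \emph{blocker}, a job of processing time $UQ^{D+1}$ whose window is exactly the gap between them. The window of both jobs of $(S,x)$ runs from the start of the bin of $S$ to the end of the bin of $x$. Within a class, the windows are nested, and outer windows have strictly larger offsets.

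There are $n=\Theta(|V|)$ jobs, and $T\le\poly(n)$. All processing times lie between $UQ^{D+1}$ and $(1+2/Q)UQ^{D+1}$. Taking $Q\ge2/\delta$ gives the required ratio.

\emph{Completeness.}
Take an exact cover. The bin of a chosen set receives its plain jobs, and the bin of any other set receives its marked jobs. The remaining job of each incidence goes to the element's bin. Every element bin receives exactly one marked job, so all bins are filled exactly. Hence $\OPT=n$.

\emph{Soundness.}
Suppose that a schedule omits $\mu$ jobs. Insert the missing blockers, deleting for each the at most two jobs that overlap it. Now at most $2\mu$ jobs are omitted, and every scheduled incidence job lies inside a bin.

The total size in a bin is at most its capacity. Call the bin \emph{full} if equality holds. The total size of all incidence jobs equals the total capacity, because $\Delta$ sums to zero over each set and over all elements. Sizes are integers bounded by a constant, so all but $O(\mu)$ bins are full.

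We claim that a full bin contains exactly one job of each of its own incidences, and no other job. It contains at most $2D$ jobs. Let $n_c$ be its number of jobs of class $c$, minus one if it has an incidence of that class. Fullness gives
\[
 e+\sum_{c=1}^Dn_cQ^c+Q^{D+1}\sum_{c=1}^Dn_c=0,
\]
where $e$ collects the terms involving $\Delta$. Here $|e|\le(2D+1)D<Q$ and $|n_c|<Q$. Reducing modulo successive powers of $Q$ gives $e=0$ and $n_c=0$ for all $c$.

The bin thus has one job of each class incident to it. The window of that job contains the bin. So the job belongs either to the bin's own incidence of that class, or to an outer incidence with a strictly larger offset. In a full bin, the offsets of the jobs sum to at most the offsets of the bin's own incidences. No outer incidence can therefore occur, which proves the claim.

Since $e=0$, a full set bin has only plain jobs or only marked jobs, and a full element bin has exactly one marked job. Choose the sets whose bins are full and hold plain jobs. Suppose that the bins of $x$ and of all sets containing $x$ are full. The two jobs of each incidence $(S,x)$ are then split between its two bins, so exactly one chosen set contains $x$. All but $O(\mu)$ elements are thus covered exactly once. If the network has gap $\gamma$, it follows that $\mu=\Omega(|V|)=\Omega(n)$.

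\emph{Several machines.}
Cover $[0,T)$ by $O(n)$ consecutive intervals of length $UQ^{D+1}$. For each interval, add $m-1$ jobs that have it as their window and fill it completely. Completeness is preserved. Suppose that an $m$-machine schedule omits $\mu$ jobs. At most $\mu$ intervals lack an added job, and each of them meets at most $2m$ executions. Delete the original jobs among these executions. The remaining original jobs run only while $m-1$ machines are occupied by added jobs, so they are pairwise disjoint in time. They form a one-machine schedule that omits at most $(2m+1)\mu$ jobs. The gap therefore persists for every fixed $m$.
\end{proof}

\section{Conclusion}

Unweighted nonpreemptive throughput maximization can be approximated within $32/31+\varepsilon$, and some ratio larger than one is NP-hard to achieve. We have not determined the optimal constant. The hardness gap is very small, and the exponent of the algorithm is an enormous function of $1/\varepsilon$.

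The loss $1/32$ is the product of $\max_aa(1-a)=1/4$ and $\max_xx(1-2x)=1/8$. Our rounding never moves or merges sampled slots, and it is natural to ask whether doing so lowers the loss. By Theorem~\ref{thm:hard}, no randomized polynomial-time method can make the loss arbitrarily small unless $\mathrm{NP}=\mathrm{RP}$.

\appendix
\section{The partition with a prescribed growth function}\label{app}

We use the elementary partition of \cite{COR} in the form of \cite[Lemmas~4 and~27]{AGTW}; see also \cite[Appendix~A]{TX}. For fixed $m,\eta$, there is a computable $K_0$ with the following property. If $\OPT\ge(6m/\eta)^3$, one can find in polynomial time a partition $\B_0$ with $|\B_0|\le\eta\OPT$, such that some schedule $O$ of at least $(1-\eta)\OPT$ jobs places every job inside a block and at most $K_0$ jobs in each block. Smaller optima are detected and solved by enumeration.

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
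Let $\B_{i+1}$ consist of the $\Lambda(K_i)$-segments of $\B_i$, and put $K_{i+1}=K_i\Lambda(K_i)$. The candidates are $(\B_i,K_i)$ for $0\le i<q$. Each block of $\B_i$ holds at most $K_i$ jobs of $O$.

If an execution lies in a boundary block of its job at some level, it does so at all later levels. It is ineligible for candidate $i$ exactly when it lies in a boundary block of $\B_{i+1}$ but not in a boundary block of $\B_i$. This happens for at most one $i$. For some candidate, at most $\eta|O|$ executions are therefore ineligible. Delete them.
\end{proof}

\end{document}
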